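\documentclass[a4paper]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\DeclareMathOperator\conv{conv}
\DeclareMathOperator\defect{def}
\def\af{{\mathrm{af}}}
\def\dom{{\mathrm{dom}}}
\def\GL{{\mathrm{GL}}}
\title{Affine Deligne--Lusztig varieties via foldings of the apartment}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine nonemptiness, dimension and the number of orbits of top dimensional irreducible components for all affine Deligne--Lusztig varieties $X_x(b)$ in the affine flag variety, with no condition on $x$ or $b$. To every set $E$ of letters in a reduced word for $x$ we attach a Newton point, by iterating a composition of reflections and foldings of the apartment. We prove that the sum of $(q-1)^{\#E}$ over the sets with a given Newton point equals the corresponding sum of class polynomials. The answer can be restated using paths of bounded length in the double Bruhat graph.
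\end{abstract}

\section{Introduction}
Affine Deligne--Lusztig varieties were introduced by Rapoport \cite{Rap}, in analogy with the varieties of Deligne and Lusztig. They describe isogeny classes in the special fibres of Shimura varieties and of moduli spaces of shtukas. This article is about the Iwahori level.

Let $G$ be a connected reductive group over a non-archimedean local field $F$ of any characteristic. We take $G$ to be quasi-split, since the general case reduces to this one \cite[Section~2]{GHN15}. Write $\breve F$ for the completed maximal unramified extension, $\sigma$ for its Frobenius and $I\subseteq G(\breve F)$ for a $\sigma$-stable Iwahori subgroup. An element $x$ of the extended affine Weyl group $\widetilde W$ and an element $b\in G(\breve F)$ define the variety
\[
X_x(b)=\{gI\in G(\breve F)/I\mid g^{-1}b\sigma(g)\in IxI\},
\]
on which the $\sigma$-centralizer $J_b(F)$ acts. It depends on $b$ only through the $\sigma$-conjugacy class $[b]\in B(G)$, which is determined by the Newton point $\nu(b)$ and the Kottwitz point $\kappa(b)$. Three questions have guided the subject.
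\begin{enumerate}[(Q1)]
\item For which pairs $(x,b)$ is $X_x(b)$ nonempty?
\item What is the dimension of a nonempty $X_x(b)$?
\item Into how many $J_b(F)$-orbits do its top dimensional irreducible components fall?
\end{enumerate}

In the affine Grassmannian, all three have uniform answers. The answer to the last one is the Chen--Zhu conjecture, proved by Nie \cite{Nie} and Zhou--Zhu \cite{ZZ}. In the affine flag variety, He \cite{He14,He15} showed that the answers are encoded in the class polynomials $f_{x,\mathcal O}$ of the Iwahori--Hecke algebra, which are computed by a branching recursion.

The explicit answers in the literature come with hypotheses. G\"ortz--He--Nie \cite{GHN15} settle (Q1) for basic $b$. Mili\'cevi\'c--Viehmann \cite{MV} and He \cite{He14,He21} treat (Q1) and (Q2) for cordial $x$, and for shrunken $x$ when $\nu(b)$ is small enough. Schremmer \cite{Sch1,Sch2} brings in the double Bruhat graph. He answers (Q1) and (Q2) for all $b$ when $x$ satisfies a regularity bound linear in the rank. He also obtains the class polynomials, and hence (Q3), when $x$ is very regular compared with its distance from $\nu(b)$. Under a hypothesis of this second kind, Sadhukhan \cite{Sad} expresses the answer to (Q3) for split groups by Demazure modules. For split groups and arbitrary $x$, G\"ortz--Haines--Kottwitz--Reuman \cite{GHKR} and Mili\'cevi\'c--Schwer--Thomas \cite{MST} describe (Q1) and (Q2) by a supremum over infinitely many orbit intersections, or families of folded galleries. That description does not count components.

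The goal set in \cite{Sch2} is a combinatorial description for all $x$ and $b$. We give one that answers the three questions at once.

Let $V$ be the apartment. For a simple affine reflection $s$, let $\pi_s:V\to V$ be the \emph{folding} along its wall: it reflects the half-space containing the base alcove and fixes the other half-space. Choose a reduced expression $x=r_\ell\cdots r_1\tau$, where the $r_j$ are simple affine reflections and $\ell(\tau)=0$. For a subset $E\subseteq\{1,\dotsc,\ell\}$, define a map $V\to V$ by
\begin{equation}\label{eq:psi}
\psi_E=g_\ell\circ\cdots\circ g_1\circ\tau\circ\sigma,\qquad
g_j=\begin{cases}\pi_{r_j},&j\in E,\\ r_j,&j\notin E.\end{cases}
\end{equation}
The limit of $\psi_E^n(p)/n$ exists and does not depend on $p\in V$. We call its dominant conjugate $\nu_E$ the \emph{Newton point of $E$}, and put
\[
\mathcal E(x,b)=\{E\subseteq\{1,\dotsc,\ell\}\mid \nu_E=\nu(b)\}.
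\]

\begin{theorem}[Cf.\ Theorem~\ref{thm:adlv}]\label{thm:intro1}
Let $x\in\widetilde W$ and $[b]\in B(G)$ be arbitrary with $\kappa(x)=\kappa(b)$. Then $X_x(b)\neq\emptyset$ if and only if $\mathcal E(x,b)\neq\emptyset$. In this case,
\[
\dim X_x(b)=\max_{E\in\mathcal E(x,b)}\#E-\langle\nu(b),2\rho\rangle,
\]
and the number of $J_b(F)$-orbits of top dimensional irreducible components is the number of sets $E$ attaining the maximum.
\end{theorem}
If $\kappa(x)\neq\kappa(b)$, the variety is empty. The theorem extends to every parahoric level (Corollary~\ref{cor:parahoric}).

For $\GL_n$, the construction is elementary. We have $V=\mathbb R^n$. The reflection $s_i$ swaps the coordinates $p_i,p_{i+1}$, where $p_0=p_n+1$, and the folding $\pi_{s_i}$ puts them in increasing order. Thus $\psi_E$ is a network of swaps and comparators, and the slopes of $\nu_E$ are the growth rates of the coordinates when the network is iterated.

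Theorem~\ref{thm:intro1} is the leading term of an exact identity. Write $\ell(\mathcal O)$ for the minimal length in a $\sigma$-conjugacy class $\mathcal O\subseteq\widetilde W$.

\begin{theorem}[Cf.\ Theorem~\ref{thm:classpoly}]\label{thm:intro2}
For all $x$ and $[b]$ with $\kappa(x)=\kappa(b)$,
\[
\sum_{\mathcal O\mapsto[b]}q^{(\ell(x)+\ell(\mathcal O))/2}\,f_{x,\mathcal O}\bigl(q^{1/2}-q^{-1/2}\bigr)=\sum_{E\in\mathcal E(x,b)}(q-1)^{\#E}.
\]
\end{theorem}
The left side is the combination of class polynomials that occurs when one counts rational points of Newton strata, cf.\ \cite{HNY}. In the range of \cite[Theorem~1.1]{Sch2}, it has a single summand.

Our third result removes both the limit and the search through $2^{\ell(x)}$ subsets.

\begin{theorem}[Cf.\ Theorem~\ref{thm:paths}]\label{thm:intro3}
In Theorem~\ref{thm:intro1}, it suffices to consider the sets $E(P,D)$ attached to the closed paths $(P,D)$ of Definition~\ref{def:paths}. Here $P$ gives a labelled path of length at most $\#\Phi^+$ in the double Bruhat graph, and $D$ is one of at most $\#W$ cones. The Newton point of $E(P,D)$ is conjugate to the orthogonal projection of the weight of $P$ onto an explicit polyhedral cone.
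\end{theorem}

The proof runs as follows. The Iwahori--Hecke algebra acts on formal sums of points of $V$, with generators acting by $s+(q-1)\pi_s$. Expanding a basis element produces the maps $\psi_E$. Formal sums of such maps do not satisfy the Hecke relations; the relations hold only after evaluation at each point of $V$. In Section~\ref{sec:foldings}, we show that the limit of $\psi^n(p)/n$ respects \emph{every} pointwise linear relation between such maps. This gives a trace on the Iwahori--Hecke algebra, which we identify in Section~\ref{sec:hecke}. The geometric consequences are drawn in Section~\ref{sec:adlv}, and Section~\ref{sec:outlook} lists what remains open.

Several ingredients have a history. The operators $s+(q-1)\pi_s$ encode the usual rule for folded galleries, and appear in this form in work of Hivert--Thi\'ery \cite{HT}. The facts on nonexpansive maps in Lemma~\ref{lem:drift} go back to Minty \cite{Min}, Pazy \cite{Paz} and Kohlberg \cite{Koh}. Detecting fixed points by an Euler characteristic is the idea behind Kottwitz's Euler--Poincar\'e functions \cite{Kot88}. For the full set $E=\{1,\dotsc,\ell\}$, our $\nu_E$ amounts to He's description of the generic Newton point by Demazure powers \cite{HeGen}. Lim's proof \cite{Lim} of an identity of He--Nie--Yu, by random convex hulls, is close in spirit to Theorem~\ref{thm:intro2}.

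\section{Notation}
We follow the conventions of \cite{Sch2}. We have $\widetilde W=W\ltimes X_\ast(T)_{\Gamma_0}=W_\af\rtimes\Omega$, where $W$ is the finite Weyl group, $W_\af$ is the affine Weyl group and $\Omega$ consists of the elements of length zero. A $\sigma$-stable special vertex identifies the apartment with $V=X_\ast(T)_{\Gamma_0}\otimes\mathbb R$, and $\varepsilon^\mu$ acts by translation by $\mu$. The affine roots are the functions $\alpha+k$, where $k\in\mathbb Z$ and $\alpha$ lies in the reduced root system $\Phi$. The sum of the positive roots is $2\rho$.

The base alcove is $\mathfrak a$, and $S_\af$ is the set of simple affine reflections. For $s\in S_\af$, let $a_s$ be the corresponding simple affine root, which is positive on $\mathfrak a$. Thus
\[
\pi_s(p)=\begin{cases}s(p),&a_s(p)\geq0,\\ p,&a_s(p)\leq 0.\end{cases}
\]
The Frobenius acts linearly on $V$ with finite order. It preserves $\mathfrak a$ and normalizes $\widetilde W$. We fix a scalar product $(\cdot,\cdot)$ on $V$ invariant under $W$ and $\sigma$, with norm $|\cdot|$. The linear part of an affine map or function $z$ is denoted $\bar z$. The dominant $W$-conjugate of $v\in V$ is $v^\dom$.

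For $x\in\widetilde W$, the Newton point is $\nu(x)=(\lim_n(x\sigma)^n(p)/n)^\dom$, and the Kottwitz point $\kappa(x)$ is the image of $x$ in the $\sigma$-coinvariants of $\Omega$. Both are constant on each $\sigma$-conjugacy class $\mathcal O\subseteq\widetilde W$. The image of $\mathcal O$ in $B(G)$ is $[b]$, written $\mathcal O\mapsto[b]$, if and only if $\nu(\mathcal O)=\nu(b)$ and $\kappa(\mathcal O)=\kappa(b)$ \cite{Kot97}.

Put $\mathbb A=\mathbb Z[q^{\pm1/2}]$. The Iwahori--Hecke algebra $\mathcal H$ has an $\mathbb A$-basis $\{S_x\}_{x\in\widetilde W}$, with $S_xS_y=S_{xy}$ when lengths add and $S_s^2=(q-1)S_s+q$ for $s\in S_\af$. Set $T_x=q^{-\ell(x)/2}S_x$ and $Q=q^{1/2}-q^{-1/2}$. Let $[\mathcal H,\mathcal H]_\sigma$ be the span of all $hh'-h'\sigma(h)$. By He--Nie \cite{HN}, there are unique \emph{class polynomials} $f_{x,\mathcal O}\in\mathbb Z_{\geq0}[Q]$ with
\begin{equation}\label{eq:classpoly}
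T_x\equiv\sum_{\mathcal O}f_{x,\mathcal O}\,T_{x_{\mathcal O}}\pmod{[\mathcal H,\mathcal H]_\sigma},
\end{equation}
for any choice of minimal length elements $x_{\mathcal O}\in\mathcal O$. They vanish unless $\kappa(\mathcal O)=\kappa(x)$.

Finally, $\mathbb A[V]$ is the free $\mathbb A$-module with a basis vector $[p]$ for each point $p\in V$.

\section{Foldings of the apartment}\label{sec:foldings}
Call a map $\psi:V\to V$ a \emph{polyhedral contraction} if $|\psi(p)-\psi(p')|\leq|p-p'|$ for all $p,p'$, and $V$ is covered by finitely many closed polyhedra on each of which $\psi$ is affine. Affine isometries and foldings are examples, and the class is closed under composition. The \emph{drift} of $\psi$ is
\[
d(\psi)=\lim_{n\to\infty}\psi^n(p)/n .
\]
Lemma~\ref{lem:drift} will show that this limit exists and is independent of $p$.

\subsection{Linear relations}
The drift is defined by composing $\psi$ with itself many times, so it has no evident reason to behave linearly. Nevertheless it does.

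\begin{theorem}\label{thm:linear}
Let $\psi_1,\dotsc,\psi_m$ be polyhedral contractions and $c_1,\dotsc,c_m\in\mathbb A$. Suppose that
\[
\sum_i c_i[\psi_i(p)]=0\in\mathbb A[V]\qquad\text{for all }p\in V.
\]
Then for every $v\in V$, the sum of the $c_i$ with $d(\psi_i)=v$ is zero.
\end{theorem}

A typical relation of this kind is $[p]+[sp]=[\pi_sp]+[s\pi_sp]$, or the result of composing it with further maps on both sides. The proof needs two lemmas.

\begin{lemma}\label{lem:drift}
Let $\psi$ be a polyhedral contraction and $R(\psi)=\{\psi(p)-p\mid p\in V\}$.
\begin{enumerate}[(a)]
\item The set $R(\psi)$ has a unique element $v$ of minimal norm. There is a point $p$ with $\psi^n(p)=p+nv$ for all $n\geq0$, and $\psi^n(p')/n\to v$ for every $p'\in V$. Thus $v=d(\psi)$.
\item The set $R(\psi)$ is closed and convex. So is $\{p\mid\psi(p)=p+r\}$, for each $r\in V$.
\end{enumerate}
\end{lemma}
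\begin{proof}
(a) The set $R(\psi)$ is a finite union of polyhedra, hence closed. Choose $v\in R(\psi)$ of minimal norm and $p$ with $\psi(p)=p+v$. For $0<t<1$ and $p_t=p+tv$, we have
\[
|v|\leq|\psi(p_t)-p_t|\leq|\psi(p_t)-\psi(p)|+|\psi(p)-p_t|\leq t|v|+(1-t)|v|.
\]
So equality holds throughout. As $\psi(p)-p_t=(1-t)v$, this forces $\psi(p_t)-\psi(p)=tv$. Letting $t\to1$ gives $\psi(p+v)=p+2v$. We may repeat the argument with $p+v$ in place of $p$, and get $\psi^n(p)=p+nv$. Since $|\psi^n(p')-\psi^n(p)|\leq|p'-p|$, the limit is $v$ for every $p'$. In particular $v$ is unique.

(b) Keep $p$ and $v$. Let $r=\psi(p')-p'$ and $u=p'-p$. Comparing the images of $p'$ and $p+nv$ gives
\[
|u+r-v-nv|^2\leq|u-nv|^2.
\]
Expand, divide by $n$ and let $n\to\infty$. The result is $(r,v)\geq|v|^2$ for all $r\in R(\psi)$.

Now let $w\notin R(\psi)$. Apply this inequality to the polyhedral contraction $p\mapsto\psi(p)-w$, whose drift $v'$ is nonzero by (a). We find that $R(\psi)$ lies in the half-space $(r-w,v')\geq|v'|^2$, which misses $w$. So $R(\psi)$ is an intersection of half-spaces.

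The second set is the fixed point set of $\psi'=\psi-r$. Let $p''$ lie on the segment between two fixed points. Then $\psi'(p'')$ is no farther from either of them than $p''$ is, so $\psi'(p'')=p''$.
\end{proof}

\begin{lemma}\label{lem:euler}
Let $K_1,\dotsc,K_m\subseteq V$ be closed convex sets whose indicator functions satisfy $\sum_ic_i1_{K_i}=0$, with $c_i\in\mathbb A$. Then for every convex set $B\subseteq V$, the sum of the $c_i$ with $K_i\cap B\neq\emptyset$ is zero.
\end{lemma}
\begin{proof}
Choose a point in each nonempty $K_i\cap B$, and let $B_0\subseteq B$ be the convex hull of these points. The sets $K_i\cap B_0$ are compact and convex, and $K_i\cap B_0$ is nonempty exactly when $K_i\cap B$ is. The Euler characteristic is a linear form on the span of the indicator functions of compact convex sets, with value $1$ on each nonempty one \cite[Section~I.7]{Bar}. Apply it to each coefficient of the relation $\sum_ic_i1_{K_i\cap B_0}=0$.
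\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Fix $r\in V$ and put $K_i=\{p\mid\psi_i(p)=p+r\}$. Taking the coefficient of $[p+r]$ in the hypothesis shows that $\sum_ic_i1_{K_i}=0$. By Lemma~\ref{lem:euler} with $B=V$, the sum of the $c_i$ with $r\in R(\psi_i)$ vanishes. Since $r$ was arbitrary,
\[
\sum_ic_i1_{R(\psi_i)}=0.
\]
This is again a relation between closed convex sets. Let $B=\{r\in V\mid |r|<|v|\}$. Both $B$ and $B\cup\{v\}$ are convex. By Lemma~\ref{lem:drift} (a), we have $d(\psi_i)=v$ if and only if $R(\psi_i)$ meets $B\cup\{v\}$ but not $B$. Apply Lemma~\ref{lem:euler} to these two convex sets and subtract.
\end{proof}

\subsection{A formula for the drift}\label{sec:formula}
This subsection is not needed for Theorems \ref{thm:intro1} and \ref{thm:intro2}. Fix a word $r_\ell\cdots r_1\tau$, not necessarily reduced, and define $\psi_E$ by \eqref{eq:psi}. Write $a_j=a_{r_j}$ and $\alpha_j=\bar a_j$.

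For $P\subseteq\{1,\dotsc,\ell\}$, we delete the letters indexed by $P$. That is, we set
\[
z_{P,0}=\tau\sigma,\qquad z_{P,j}=\begin{cases}z_{P,j-1},&j\in P,\\ r_jz_{P,j-1},&j\notin P,\end{cases}\qquad z_P=z_{P,\ell}.
\]
Let $V_P$ be the fixed space of $\bar z_P$. The \emph{weight} $\lambda_P=d(z_P)$ is the orthogonal projection of $z_P(0)$ to $V_P$. Hence
\begin{equation}\label{eq:weight}
(z_P(p)-p,\xi)=(\lambda_P,\xi)\qquad\text{for all }p\in V,\ \xi\in V_P.
\end{equation}
Define roots $\beta_{P,j}=-\alpha_j\circ\bar z_{P,j}\in\Phi$. For $E\supseteq P$, define the cone
\[
C(P,E)=\{\xi\in V_P\mid\beta_{P,j}(\xi)>0\text{ for all }j\in E\}.
\]

\begin{proposition}\label{prop:formula}
For every $E$, there is exactly one subset $P\subseteq E$ with $C(P,E)\neq\emptyset$. The drift of $\psi_E$ is the point of the closure of $C(P,E)$ that is nearest to $\lambda_P$.
\end{proposition}
\begin{proof}
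For $j\notin E$, let $\bar g_j=\bar r_j$. For $j\in E$, let $\bar g_j$ be the linear folding that reflects $\{\alpha_j\geq0\}$ and fixes $\{\alpha_j\leq0\}$. Put $\bar\psi=\bar g_\ell\cdots\bar g_1\bar\tau\sigma$. This contraction is positively homogeneous, and $\psi_E-\bar\psi$ is bounded. The \emph{trajectory} of $\xi\in V$ is the sequence $\xi_0=\bar\tau\sigma\xi$, $\xi_j=\bar g_j\xi_{j-1}$.

If $\xi\in C(P,E)$, induction on $j$ shows that $\xi_j=\bar z_{P,j}\xi$, and that $\alpha_j(\xi_{j-1})$ is negative for $j\in P$ and positive for $j\in E\setminus P$. In particular $\bar\psi(\xi)=\xi$.

A folding strictly decreases the distance between two points on strictly opposite sides of its wall. Periodic points of $\bar\psi$ return to their original distance, and no step increases distances. Therefore
\begin{equation}\label{eq:sameside}
\alpha_j(\xi_{j-1})\,\alpha_j(\xi'_{j-1})\geq0\qquad\text{for all }j\in E\text{ and all periodic }\xi,\xi'.
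\end{equation}
This proves that $P$ is unique.

The forward orbit of a regular vector under $\bar\psi$ is finite and consists of regular vectors. So there is a regular periodic point $\xi$. Put $P=\{j\in E\mid\alpha_j(\xi_{j-1})<0\}$. By \eqref{eq:sameside}, all points in the orbit of $\xi$ give the same set $P$. On this orbit, $\bar\psi$ therefore agrees with $\bar z_P$, and $\beta_{P,j}>0$ for $j\in E$. The average of the orbit lies in $C(P,E)$, which proves existence.

Let $\overline C$ be the closure of $C(P,E)$, given by the weak inequalities. Let $v=d(\psi_E)$, and choose $p$ with $\psi_E^n(p)=p+nv$. The nearest point is characterized by the following three conditions.

\emph{(i) $v\in\overline C$.} Dividing $\psi_E(p+nv)=p+(n+1)v$ by $n$ and passing to the limit gives $\bar\psi(v)=v$. Compare $v$ with a point of $C(P,E)$ using \eqref{eq:sameside}. We get $v_j=\bar z_{P,j}v$ for all $j$, and $\beta_{P,j}(v)\geq0$ for $j\in E$. The case $j=\ell$ shows $v\in V_P$.

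\emph{(ii) $(v-\lambda_P,\xi)\geq0$ for $\xi\in\overline C$.} We may assume $\xi\in C(P,E)$. For large $n$, we have $\psi_E(p+n\xi)=z_P(p)+n\xi$. Hence $|\psi_E(p)-z_P(p)-n\xi|\leq n|\xi|$, which implies $(\psi_E(p)-z_P(p),\xi)\geq0$. Now use \eqref{eq:weight}.

\emph{(iii) $(v-\lambda_P,v)=0$.} Take $n$ large and $p'=p+nv$. Put $y_j=g_j\cdots g_1\tau\sigma(p')$ and $y_j'=z_{P,j}(p')$. Note that $y_j-nv_j$ is bounded independently of $n$. We claim that $(y_j-y'_j,v_j)=0$ for all $j$. This is clear for $j=0$. Suppose that $j\notin E$, or that $\alpha_j(v_j)\neq0$. Then step $j$ applies one and the same isometry to $y_{j-1}$ and $y'_{j-1}$, and applies its linear part to $v_{j-1}$. In the remaining case, $v_j=v_{j-1}$ and both points move orthogonally to this vector. The claim follows. For $j=\ell$, it reads $(\psi_E(p')-z_P(p'),v)=0$, which is (iii) by \eqref{eq:weight}.
\end{proof}

\section{Iwahori--Hecke algebra}\label{sec:hecke}
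For $x\in\widetilde W$ with a chosen reduced expression and a dominant $\nu\in V$, put
\[
N_{x,\nu}(q)=\sum_{E\text{ with }\nu_E=\nu}(q-1)^{\#E}.
\]

\begin{theorem}\label{thm:classpoly}
For all $x$ and $\nu$,
\[
N_{x,\nu}(q)=\sum_{\mathcal O\text{ with }\nu(\mathcal O)=\nu}q^{(\ell(x)+\ell(\mathcal O))/2}f_{x,\mathcal O}.
\]
\end{theorem}

\begin{remark}
\begin{enumerate}[(a)]
\item Only classes with $\kappa(\mathcal O)=\kappa(x)$ contribute, so this is Theorem~\ref{thm:intro2}.
\item The individual points $\nu_E$ may depend on the reduced expression. The theorem shows that the number of sets with given cardinality and given Newton point does not.
\item If only one class $\mathcal O$ maps to $[b]$, for example if $\nu(b)$ is regular, we obtain the class polynomial $f_{x,\mathcal O}$ itself for every $x$.
\end{enumerate}
\end{remark}

\begin{lemma}\label{lem:module}
The formulas
\[
S_s[p]=[sp]+(q-1)[\pi_sp]\quad(s\in S_\af),\qquad S_\tau[p]=[\tau p]\quad(\tau\in\Omega)
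\]
make $\mathbb A[V]$ an $\mathcal H$-module.
\end{lemma}
\begin{proof}
Let $\mathcal H_\af$ be the subalgebra attached to $W_\af$. Each $W_\af$-orbit in $V$ contains a unique point $p$ of the closure of $\mathfrak a$. Its stabilizer is a finite standard parabolic subgroup $W_J$. Put $e=\sum_{u\in W_J}S_u$. The left ideal $\mathcal H_\af e$ has the basis $q^{-\ell(y)}S_ye$, where $y$ is minimal in $yW_J$. Identify this basis vector with $[yp]$. For $s\in S_\af$, there are three cases.
\begin{itemize}
\item If $a_s(yp)>0$, then $sy>y$ and $sy$ is minimal in its coset. So $S_s[yp]=q[syp]$.
\item If $a_s(yp)<0$, then $sy<y$. So $S_s[yp]=[syp]+(q-1)[yp]$.
\item If $a_s(yp)=0$, then $sy=yr$ for some $r\in J$. So $S_s[yp]=q[yp]$.
\end{itemize}
Each case agrees with the stated formula. The action extends to $\mathcal H$ because $\tau\pi_s\tau^{-1}=\pi_{\tau s\tau^{-1}}$.
\end{proof}

Let $\mathcal M$ be the monoid of maps $V\to V$ generated by $\widetilde W$ and the foldings $\pi_s$. A \emph{lift} of $h\in\mathcal H$ is a finite formal sum $\sum_ic_i\varphi_i$, with $c_i\in\mathbb A$ and $\varphi_i\in\mathcal M$, such that
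\[
h[p]=\sum_ic_i[\varphi_i(p)]\qquad\text{for all }p\in V.
\]
A product of lifts is a lift of the product, so every $h$ has a lift. Conjugating a lift of $h$ by $\sigma$ gives a lift of $\sigma(h)$. For dominant $\nu$, we define
\[
\Lambda_\nu(h)=\sum_{i\text{ with }d(\varphi_i\sigma)^\dom=\nu}c_i\in\mathbb A.
\]

\begin{lemma}\label{lem:trace}
The value $\Lambda_\nu(h)$ does not depend on the lift. The linear form $\Lambda_\nu$ vanishes on $[\mathcal H,\mathcal H]_\sigma$, and $\Lambda_\nu(S_x)=N_{x,\nu}(q)$ for every reduced expression of $x$.
\end{lemma}
\begin{proof}
For the first claim, compose the difference of two lifts with $\sigma$. Then apply Theorem~\ref{thm:linear} to each $v\in W\nu$.

For the second claim, it suffices to show that $\varphi\varphi'\sigma$ and $\varphi'(\sigma\varphi\sigma^{-1})\sigma=\varphi'\sigma\varphi$ have $W$-conjugate drifts for all $\varphi,\varphi'\in\mathcal M$. We have
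\[
\varphi\bigl((\varphi'\sigma\varphi)^n(p)\bigr)=(\varphi\varphi'\sigma)^n(\varphi(p)).
\]
There is a finite subset of $\widetilde W$ such that $\varphi$ agrees at each point of $V$ with one of its elements. So for infinitely many $n$, the outer $\varphi$ on the left acts by the same $y\in\widetilde W$. Dividing by $n$ gives $\bar y\,d(\varphi'\sigma\varphi)=d(\varphi\varphi'\sigma)$.

For the last claim, expand the lift $(r_\ell+(q-1)\pi_{r_\ell})\cdots(r_1+(q-1)\pi_{r_1})\tau$ of $S_x$.
\end{proof}

An element $z\in\widetilde W$ is \emph{straight} if $\ell(z\sigma(z)\cdots\sigma^{n-1}(z))=n\ell(z)$ for all $n\geq1$. We use the following result of He--Nie \cite{HN}, stated in \cite[Theorem~2.3]{He14}. Every class $\mathcal O$ contains a minimal length element $x_{\mathcal O}=uz$ of the following form. There is a set $J\subseteq S_\af$ with $W_J$ finite and $u\in W_J$, and $z$ is a straight element, minimal in $W_Jz$, with $z\sigma(J)z^{-1}=J$.

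\begin{lemma}\label{lem:minimal}
For this element, $\Lambda_\nu(S_{x_{\mathcal O}})$ equals $q^{\ell(\mathcal O)}$ if $\nu=\nu(\mathcal O)$, and equals $0$ otherwise.
\end{lemma}
\begin{proof}
Take the concatenation of reduced expressions for $u$ and $z$. Choose a point $p$ in the closure of $\mathfrak a$ that is fixed by $W_J$, and put $p_n=(z\sigma)^n(p)$. Since $z\sigma$ normalizes $W_J$, every $p_n$ is fixed by $W_J$. We claim that $\psi_E(p_n)=p_{n+1}$ for all $E$ and $n\geq0$.

The point $p'=\sigma^{n+1}(p)$ lies in the closure of $\mathfrak a$, and $\sigma(p_n)=\sigma(z)\cdots\sigma^n(z)p'$. The map $\psi_E$ first reads the letters of $z$. Inductively, such a letter $s$ is applied to a point $yp'$, where $y$ and $sy$ are consecutive final segments of the length additive product $z\sigma(z)\cdots\sigma^n(z)$. Then $sy>y$, so $a_s(yp')\geq0$, so $\pi_s$ and $s$ agree at this point. After the letters of $z$ we have thus reached $p_{n+1}$, whatever $E$ is. This point is fixed by the letters of $u$ and by their foldings. The claim follows.

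Hence $\nu_E=\nu_\emptyset=\nu(\mathcal O)$ for all $E$. It remains to note that $\sum_E(q-1)^{\#E}=q^{\ell(\mathcal O)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classpoly}]
By \eqref{eq:classpoly}, we have
\[
S_x\equiv\sum_{\mathcal O}q^{(\ell(x)-\ell(\mathcal O))/2}f_{x,\mathcal O}\,S_{x_{\mathcal O}}\pmod{[\mathcal H,\mathcal H]_\sigma}.
\]
Apply $\Lambda_\nu$, and use Lemmas \ref{lem:trace} and \ref{lem:minimal}.
\end{proof}

\section{Affine Deligne--Lusztig varieties}\label{sec:adlv}
\subsection{Nonemptiness, dimension and components}
The passage to geometry is provided by the following theorem of He, which we quote in the form used in \cite{Sch2}.

\begin{theorem}[{\cite[Theorem~6.1]{He14}, \cite[Theorem~2.19]{He15}}]\label{thm:he}
Put $f_{x,[b]}=\sum_{\mathcal O\mapsto[b]}Q^{\ell(\mathcal O)}f_{x,\mathcal O}$. The variety $X_x(b)$ is nonempty exactly when $f_{x,[b]}\neq0$. Its dimension is then $\frac12(\ell(x)+\deg f_{x,[b]})-\langle\nu(b),2\rho\rangle$, and the leading coefficient of $f_{x,[b]}$ counts the $J_b(F)$-orbits of its top dimensional irreducible components.
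\end{theorem}

\begin{theorem}\label{thm:adlv}
Let $x\in\widetilde W$ and $[b]\in B(G)$ with $\kappa(x)=\kappa(b)$. Fix any reduced expression for $x$.
\begin{enumerate}[(a)]
\item We have $X_x(b)\neq\emptyset$ if and only if $\mathcal E(x,b)\neq\emptyset$.
\item In this case, let $e$ be the largest cardinality of a set in $\mathcal E(x,b)$. Then
\[
\dim X_x(b)=e-\langle\nu(b),2\rho\rangle.
\]
\item The number of $J_b(F)$-orbits of top dimensional irreducible components of $X_x(b)$ is the number of sets in $\mathcal E(x,b)$ of cardinality $e$.
\end{enumerate}
\end{theorem}
\begin{proof}
Consider Theorem~\ref{thm:classpoly} for $\nu=\nu(b)$. The polynomials $f_{x,\mathcal O}$ have non-negative coefficients, and $Q=q^{1/2}(1-q^{-1})$. So the right side vanishes if and only if $f_{x,[b]}=0$. Otherwise its leading term is $c\,q^{(\ell(x)+\deg f_{x,[b]})/2}$, where $c$ is the leading coefficient of $f_{x,[b]}$. The left side vanishes if and only if $\mathcal E(x,b)=\emptyset$. Otherwise its leading term is $c'q^e$, where $c'$ counts the sets of cardinality $e$. Now apply Theorem~\ref{thm:he}.
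\end{proof}

Let $K\subseteq S_\af$ be $\sigma$-stable with $W_K$ finite. Write $w_K$ for the longest element of $W_K$ and $\mathcal K$ for the parahoric subgroup. Let $Z\subseteq\widetilde W$ be a double coset of $W_K$, or the set $W_K\operatorname{Adm}(\mu)W_K$ attached to an admissible set. Put
\[
X_Z(b)_K=\{g\mathcal K\mid g^{-1}b\sigma(g)\in IZI\}.
\]
In the second case, this is the union $X(\mu,b)_K$ that occurs for Shimura varieties.

\begin{corollary}\label{cor:parahoric}
Consider the pairs $(x,E)$ with $x\in Z$, $\kappa(x)=\kappa(b)$ and $E\in\mathcal E(x,b)$. Such a pair exists if and only if $X_Z(b)_K\neq\emptyset$. In this case,
\[
\dim X_Z(b)_K=\max\#E-\langle\nu(b),2\rho\rangle-\ell(w_K),
\]
and the number of pairs attaining the maximum is the number of $J_b(F)$-orbits of top dimensional irreducible components.
\end{corollary}
\begin{proof}
The preimage of $X_Z(b)_K$ in the affine flag variety is the finite disjoint union of the $X_x(b)$ for $x\in Z$. The projection is a $J_b(F)$-equivariant fibre bundle, and its fibre $\mathcal K/I$ is irreducible of dimension $\ell(w_K)$. So the claim follows from Theorem~\ref{thm:adlv}.
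\end{proof}

\subsection{Paths in the double Bruhat graph}
Fix a reduced expression $x=r_\ell\cdots r_1\tau$, and use the notation of Section~\ref{sec:formula}. Recall that the double Bruhat graph has vertex set $W$, and an edge $u\to us_\delta$ for all $u\in W$ and $\delta\in\Phi^+$. In a labelled path, each edge carries an integer, which is required to be $\geq0$ if the edge goes up in the Bruhat order and $\geq1$ otherwise.

\begin{definition}\label{def:paths}
Let $P\subseteq\{1,\dotsc,\ell\}$. Let $n(P)$ be the number of indices $j$ for which $\beta_{P,j}$ vanishes on $V_P$. The remaining $\beta_{P,j}$ define a hyperplane arrangement in $V_P$.
\begin{enumerate}[(a)]
\item A \emph{closed path} for $x$ is a pair $(P,D)$, where $D$ is an open chamber of this arrangement and $\beta_{P,j}>0$ on $D$ for all $j\in P$.
\item We put $E(P,D)=\{j\mid\beta_{P,j}>0\text{ on }D\}$.
\item We let $\nu(P,D)$ be the dominant conjugate of the orthogonal projection of $\lambda_P$ onto the cone $\{\xi\in V_P\mid\beta_{P,j}(\xi)\geq0\text{ for all }j\in E(P,D)\}$.
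\item We choose $\xi\in D$, and let $2\rho_D$ be the sum of the roots that are positive on $\xi$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:paths}
Let $\kappa(x)=\kappa(b)$, and let $\mathcal P$ be the set of closed paths for $x$ with $\nu(P,D)=\nu(b)$. Then $X_x(b)\neq\emptyset$ if and only if $\mathcal P\neq\emptyset$. In this case,
\[
\dim X_x(b)=\max_{(P,D)\in\mathcal P}\frac12\Bigl(\ell(x)+\#P-n(P)+\langle\lambda_P,2\rho_D\rangle\Bigr)-\langle\nu(b),2\rho\rangle,
\]
and the number of closed paths attaining the maximum is the number of $J_b(F)$-orbits of top dimensional irreducible components.

For every closed path, $P$ is encoded by a labelled path of length $\#P\leq\#\Phi^+$ in the double Bruhat graph. For each $P$, there are at most $\#W$ choices of $D$.
\end{theorem}

\begin{remark}
\begin{enumerate}[(a)]
\item For fixed $G$, the number of closed paths is $O(\ell(x)^{\#\Phi^+})$.
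\item Suppose that $G$ is split, that $z_P$ is the translation by the $\lambda$-invariant $\lambda(b)$ of \cite{HV}, and that $D$ contains the open dominant chamber. Then $n(P)=0$. Since $\defect(b)=\langle\nu(b)-\lambda(b),2\rho\rangle$, the contribution of $(P,D)$ becomes
\[
\tfrac12\bigl(\ell(x)+\#P-\langle\nu(b),2\rho\rangle-\defect(b)\bigr).
\]
This is the shape of the formula in \cite[Theorem~1.3]{Sch2}.
\end{enumerate}
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:paths}]
\emph{Step 1: the largest sets come from closed paths.} For a closed path, we have $D\subseteq C(P,E(P,D))$. By Proposition~\ref{prop:formula}, the set $E(P,D)$ determines $P$ and has Newton point $\nu(P,D)$. It also determines the signs of all $\beta_{P,j}$ on $D$, hence $D$ itself. So $(P,D)\mapsto E(P,D)$ embeds $\mathcal P$ into $\mathcal E(x,b)$.

Let $E\in\mathcal E(x,b)$ be maximal under inclusion. Take $P$ as in Proposition~\ref{prop:formula}, and let $v=d(\psi_E)$. Choose $\xi\in C(P,E)$ on no hyperplane of the arrangement. For small $t>0$, the points $v+t\xi$ lie in $C(P,E)$ and in a single chamber $D$. Then $(P,D)$ is a closed path, the set $E'=E(P,D)$ contains $E$, and
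\[
v\in\overline D\subseteq\overline{C(P,E')}\subseteq\overline{C(P,E)}.
\]
As $v$ is the point nearest to $\lambda_P$ in the last cone, it is also the nearest point in $\overline{C(P,E')}$. Thus $\nu_{E'}=\nu_E$, and $E=E'$ by maximality.

\emph{Step 2: the cardinality of $E(P,D)$.} Let $\xi\in D$ be the chosen point. For an alcove $\mathfrak b$, put $H(\mathfrak b)=\sum_{\alpha(\xi)>0}\lfloor\alpha(p)\rfloor$, where $p\in\mathfrak b$. Consider the alcoves $\mathfrak b_j=z_{P,j}^{-1}\mathfrak a$, starting with $\mathfrak b_0=\mathfrak a$.

If $j\in P$, then $\mathfrak b_j=\mathfrak b_{j-1}$. If $j\notin P$, the two alcoves are separated only by the wall of $a_j\circ z_{P,j}$. This affine root is positive on $\mathfrak b_j$ and has linear part $-\beta_{P,j}$. So $H(\mathfrak b_{j-1})-H(\mathfrak b_j)$ is the sign of $\beta_{P,j}(\xi)$. Let $m_+$ and $m_-$ count the indices $j\notin P$ where this sign is $+1$ and $-1$, respectively. Then $m_+-m_-=H(\mathfrak a)-H(z_P^{-1}\mathfrak a)$.

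The map $\bar z_P$ permutes the roots that are positive on $\xi$. Hence $H(z_P\mathfrak b)-H(\mathfrak b)$ is independent of $\mathfrak b$. Passing to a power of $z_P$ that is a translation, we see that it equals $\langle\lambda_P,2\rho_D\rangle$. Since $\ell=\#P+m_++m_-+n(P)$, we get
\[
\#E(P,D)=\#P+m_+=\tfrac12\bigl(\ell(x)+\#P-n(P)+\langle\lambda_P,2\rho_D\rangle\bigr).
\]
Together with Step 1 and Theorem~\ref{thm:adlv}, this proves the geometric statements.

\emph{Step 3: the path.} The expression for $x$ is reduced. So the affine roots $\gamma_j=a_j\circ z_{\emptyset,j-1}$ are distinct, positive on $\mathfrak a$ and negative on $(x\sigma)^{-1}\mathfrak a$. Their linear parts are all positive on the difference of two generic points of these alcoves. Hence there is $w\in W$ such that $\delta_j=w^{-1}\bar\gamma_j\in\Phi^+$ for all $j$.

Choose a regular vector $\eta\in V$ so close to $\xi$ that $\beta_{P,j}(\eta)>0$ for $j\in P$. Put $\eta_j=\bar z_{\emptyset,j}^{-1}\bar z_{P,j}\eta$, and let $u_j\in W$ be the element for which $u_jw^{-1}\eta_j$ is antidominant. For $j\notin P$, we have $\eta_j=\eta_{j-1}$. For $j\in P$, we have
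\[
\eta_j=s_{\bar\gamma_j}\eta_{j-1},\qquad\bar\gamma_j(\eta_{j-1})=-\beta_{P,j}(\eta)<0.
\]
This means $u_j=u_{j-1}s_{\delta_j}$ and $u_{j-1}\delta_j\in\Phi^+$. So the indices in $P$ give a path that goes up in the Bruhat order at every edge, and $\#P\leq\#\Phi^+$. Label the edge of $j$ by $\gamma_j(0)\geq0$. The edge and its label determine $\gamma_j$, and hence $j$.

Finally, each closed Weyl chamber meets at most one chamber of the arrangement in $V_P$. So there are at most $\#W$ of the latter.
\end{proof}

\subsection{Examples}
\begin{example}
The last section of \cite{Sch2} considers $G=\GL_4$, the non-shrunken element $x=s_3s_2s_1\varepsilon^{(1,0,1,0)}$ and basic $b$. There the variety has dimension $4$, whereas the formula for regular elements would give $5$ for both length positive elements.

With $\omega(p)=(p_4+1,p_1,p_2,p_3)$, a reduced expression is $x=s_1s_3s_2s_1s_0s_1s_3\omega^2$. Start at $p=(0,\frac12,0,\frac12)$ and apply $s_0s_1s_3\omega^2$. This gives $(1,1,\frac12,\frac12)$. The four remaining letters act as follows:
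\[
(1,1,\tfrac12,\tfrac12)\xrightarrow{s_1}(1,1,\tfrac12,\tfrac12)\xrightarrow{s_2}(1,\tfrac12,1,\tfrac12)\xrightarrow{s_3}(1,\tfrac12,\tfrac12,1)\xrightarrow{s_1}(\tfrac12,1,\tfrac12,1).
\]
At each of these steps the folding agrees with the reflection, and the end point is $p+(\frac12,\frac12,\frac12,\frac12)$. So all sixteen subsets of these four letters are basic, and they contribute $q^4$. A direct computation of the class polynomials also gives $q^4$, so there are no other basic subsets. We find dimension $4$ and a single orbit of top dimensional components.
\end{example}

\begin{example}
We check our result against the known theory of the affine Grassmannian. Let $G$ be split, $\mu$ dominant and $h=\sum_{x\in W\varepsilon^\mu W}S_x$. For the simple reflections $s\in W$, we have $hS_s=qh$. Hence $h[p]=h[p^\dom]$.

The map $\dom:p\mapsto p^\dom$ is a composition of maps $s\pi_s$. So $h$ has a lift consisting of maps $\varphi\circ\dom$. As in Lemma~\ref{lem:trace}, we may replace these by $\dom\circ\varphi$ when computing Newton points. Deep inside the dominant chamber, $\dom\circ\varphi$ is a translation by some $\lambda$, and the cone of Proposition~\ref{prop:formula} is the dominant chamber. The drift is therefore the dominant vector $\conv(\lambda)$ nearest to $\lambda$.

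The total coefficient of the maps with given $\lambda$ is the total coefficient of the orbit $W(\eta+\lambda)$ in $h[\eta]$, for a very dominant coweight $\eta$. This is a normalized structure constant of the spherical Hecke algebra. By Macdonald's formula \cite{Mac}, we obtain
\[
\sum_{x\in W\varepsilon^\mu W}N_{x,\nu}(q)=\Bigl(\sum_{w\in W}q^{\ell(w)}\Bigr)\sum_{\conv(\lambda)=\nu}q^{\langle\mu+\lambda,\rho\rangle}m_{\mu,\lambda}(q^{-1}).
\]
Here $m_{\mu,\lambda}(t)$ is the coefficient of $e^\lambda$ in the Hall--Littlewood polynomial of $\mu$. Its value at $0$ is the weight multiplicity $\dim V_\mu(\lambda)$ for the dual group. For $\nu=\nu(b)$ and $\kappa(b)=\kappa(\varepsilon^\mu)$, the largest possible $\lambda$ is $\lambda(b)$. When it is a weight of $V_\mu$, Corollary~\ref{cor:parahoric} gives the dimension $\langle\mu-\nu(b),\rho\rangle-\frac12\defect(b)$ and $\dim V_\mu(\lambda(b))$ orbits of top dimensional components. These are the known dimension formula and the numerical Chen--Zhu formula \cite{Nie,ZZ}.
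\end{example}

\section{Outlook}\label{sec:outlook}
Our answer to (Q2) is a maximum over an explicit finite set. For special families of elements, it remains of interest to evaluate this maximum in closed form. The two conjectures at the end of \cite{Sch2} are statements of this kind, and we make no claim about them here. Another such family consists of the elements indexing Ekedahl--Oort strata. There, Theorem~\ref{thm:adlv} (a) decides which Newton strata are met, whenever the comparison with Shimura varieties in \cite[Section~7]{GHN19} applies.

Theorem~\ref{thm:adlv} (c) is an equality of numbers. We do not construct a bijection between the largest sets $E$ and the orbits of components. One may ask for such a bijection, and whether the stabilizer of a component can be read off from the convex set on which $\psi_E$ acts as translation by its drift. Similarly, Theorem~\ref{thm:classpoly} does not separate the classes $\mathcal O$ that have the same image in $B(G)$.

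Finally, foldings make sense on the Davis complex of any Coxeter group. He--Schremmer \cite{HS} have related class polynomials to the dimensions of basic Deligne--Lusztig varieties of Kac--Moody groups. It would be interesting to know whether Theorem~\ref{thm:classpoly} extends to that setting for all straight conjugacy classes.

\end{document}
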